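\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\hg}{hg}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}
\newcommand{\case}[2]{\par\medskip\noindent\textbf{Case #1:} \emph{#2}\par\smallskip}

\title{A proof of the list Erd\H{o}s--Faber--Lov\'asz conjecture for large $n$}
\author{Claude}
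\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Faber conjectured in 2017 that every linear hypergraph on $n$ vertices has list chromatic index at most $n$. We prove this for all large $n$, strengthening the theorem of Kang, Kelly, K\"uhn, Methuku and Osthus on the Erd\H{o}s--Faber--Lov\'asz conjecture. For large $n$, we also determine all linear hypergraphs on $n$ vertices whose chromatic index equals $n$.
\end{abstract}
\maketitle

\section{Introduction}

Many bounds on the chromatic index are expected to remain true when each edge must be coloured from its own list, but few of these list versions are known exactly. Two exceptions are Galvin's theorem on bipartite multigraphs~\cite{Gal} and the theorem of H\"aggkvist and Janssen~\cite{HJ} that $\chi'_\ell(K_n)\le n$. Here the \emph{list chromatic index} $\chi'_\ell(\cH)$ of a hypergraph $\cH$ is the least $q$ such that, given any list of $q$ colours for each edge, the edges can be coloured from their lists so that intersecting edges receive distinct colours. Restricting to identical lists gives the chromatic index $\chi'(\cH)$. A hypergraph is \emph{linear} if no two of its edges share more than one vertex.

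\subsection{The list Erd\H{o}s--Faber--Lov\'asz conjecture}

The Erd\H{o}s--Faber--Lov\'asz (EFL) conjecture of 1972 (see~\cite{Erd}) asserts that $\chi'(\cH)\le n$ for every linear hypergraph $\cH$ on $n$ vertices. Kang, Kelly, K\"uhn, Methuku and Osthus~\cite{EFL} proved it for large $n$. Faber~\cite{Fab} conjectured that in fact $\chi'_\ell(\cH)\le n$. This question was raised again in~\cite{EFL,tEFL} and in the survey~\cite[Conjecture~4.6]{Sur}.

The methods of Kahn~\cite{K92,K96} give $\chi'_\ell(\cH)\le n+o(n)$. Faber and Harris~\cite{FH} proved the list conjecture when all edge sizes lie between $3$ and $c\sqrt n$, for a small constant $c>0$. The strongest previous result is due to Kang, Kelly, K\"uhn, Methuku and Osthus~\cite{tEFL}. For fixed $\eps>0$ and large $n$, they proved it for hypergraphs of maximum degree at most $(1-\eps)n$, and showed that projective planes are the only extremal examples in this range. They also posed the problem of finding all extremal examples for the EFL conjecture.

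\subsection{Main results}

We prove Faber's conjecture for large $n$, with no condition on the degrees.

\begin{theorem}\label{thm:main}
There is $n_0$ such that every linear hypergraph $\cH$ on $n\ge n_0$ vertices satisfies $\chi'_\ell(\cH)\le n$.
\end{theorem}

The case of identical lists is the main theorem of~\cite{EFL}. Our second result determines when that theorem is tight. We may ignore singleton edges here, since adding them changes the chromatic index only if the maximum degree comes to exceed it.

\begin{theorem}\label{thm:ext}
Let $n$ be sufficiently large, and let $\cH$ be a linear hypergraph on $n$ vertices without singleton edges. Then $\chi'(\cH)=n$ if one of the following holds, and $\chi'(\cH)\le n-1$ otherwise.
\begin{enumerate}[\rm(a)]
\item $\cH$ is a projective plane.
\item $n$ is odd and $\sum_{e\in\cH}\lfloor |e|/2\rfloor>(n-1)^2/2$.
\item $\cH$ consists of an edge $e$ with $n-|e|$ odd, together with all pairs of vertices not contained in $e$.
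\end{enumerate}
\end{theorem}

The examples in (a) and (c) and the graphs in (b) were already known (see~\cite{Sur}). To illustrate (b), let $n$ be large and odd, and replace $m$ edge-disjoint triangles of $K_n$ by edges of size three. The resulting hypergraph has chromatic index $n$ exactly when $m<(n-1)/4$.

We use several results of~\cite{EFL,tEFL} on large edges, but not the main theorem of~\cite{EFL}. The other main inputs are Galvin's kernel method~\cite{Gal}, a colour-degree version of Kahn's theorem~\cite{KKO}, and a theorem of Casselgren and Pham~\cite{CP} on completing $1$-factorisations.

\subsection{Related results and open problems}

Our proof needs $n$ to be large, so it settles neither conjecture for all $n$. It also does not give the conjecture of Berge~\cite{Ber} and F\"uredi~\cite{Fur}, in which $n$ is replaced by $\max_v|\bigcup_{e\ni v}e|$. We expect that Theorem~\ref{thm:ext} holds for $\chi'_\ell$ as well, but we do not prove this. It would imply that $\chi'_\ell(K_n)=n-1$ for all large even $n$, which is known for some infinite families of $n$~\cite{Jaf,Sch}.

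\section{Overview}

The proof in~\cite{EFL} sets aside a reservoir of edges of size two. Unless $\cH$ is close to a projective plane, it finishes by colouring what remains of the reservoir with colours that have not been used before. We also use a reservoir, but with lists there may be no such common set of colours.

\subsection{Palettes}
The difficult vertices $u$ are those of degree close to $n$ at which most lists are close to a common \emph{palette} $P_u$. If $|P_u|=n-J$, then about $J$ edges at $u$ must receive colours outside $P_u$, and there may be no room for error in this number. We meet all these demands at once by applying the kernel method to a sparse bipartite graph (Lemma~\ref{lem:palette}). This may leave some of its edges uncoloured, but each vertex still sees enough colours outside its palette.

\subsection{Loose and tight lists}
Giving weight $1/n$ to each colour in each list defines a fractional colouring. We call the lists \emph{loose} if these weights can be perturbed so that linearly many vertices have spare capacity in every colour. In this case the reservoir joins the difficult vertices to those with spare capacity. We colour all other edges by a nibble theorem, and then colour the reservoir one star at a time.

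If the lists are not loose, a spectral argument shows that they are \emph{tight}: almost all pairs $uv$ are edges, with list close to $C\cup D_u\cup D_v$. Here $C$ is fixed, the sets $D_v$ have size about $(n-|C|)/2$, and each colour lies in few of them. A colour of $C$ can be used on about $n/2$ edges, while a colour of $D_v$ accounts for one edge at $v$. We colour all irregular edges in such a way that the remaining capacity is at least the number of remaining edges, and then use an exact completion lemma.

\subsection{Organisation of the paper}
Sections~\ref{sec:not} and~\ref{sec:pre} contain notation and tools. We colour the large edges in Section~\ref{sec:large} and treat palettes in Section~\ref{sec:pal}. Section~\ref{sec:str} proves the dichotomy between loose and tight lists. Loose lists are handled in Section~\ref{sec:loose}, and tight lists in Sections~\ref{sec:comp} and~\ref{sec:tight}. The two theorems are proved in Section~\ref{sec:proofs}.

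\section{Notation}\label{sec:not}

Constants in a hierarchy such as $a\ll b\ll 1$ are positive, and each is sufficiently small in terms of those to its right. The constants implicit in $O(\cdot)$ are absolute. We omit rounding where it has no effect, and write $x^+:=\max\{x,0\}$ and $x^-:=(-x)^+$.

Unless stated otherwise, $\cH$ is a linear hypergraph without singleton edges on a set $V$ of $n$ vertices, and $L$ gives each edge a list of exactly $n$ colours. Edges of size two are \emph{graph edges} and form the graph $G$. The other edges are \emph{hyperedges}. The \emph{slack} of a vertex $v$ is $t(v):=n-1-d_\cH(v)$. If $a(v)$ is the number of other vertices sharing no edge with $v$, then
\begin{equation}\label{eq:slack}
t(v)=a(v)+\sum_{e\ni v}(|e|-2)\qquad\text{and}\qquad n-1-d_G(v)=a(v)+\sum_{e\ni v,\ |e|\ge3}(|e|-1).
\end{equation}
So $v$ lies in at most $t(v)$ hyperedges, and $t(v)\le n-1-d_G(v)\le 2t(v)$. As in~\cite{EFL}, the \emph{volume} of a set of edges is $\sum_e\binom{|e|}2/\binom n2$, which is at most $1$. A set of edges is \emph{$d$-degenerate} if it can be ordered so that each edge meets at most $d$ earlier ones.

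A \emph{colouring} is a proper colouring of some of the edges from their lists. A \emph{slot} is a pair $(v,c)$ of a vertex and a colour. If an edge at $v$ has colour $c$, then $v$ \emph{sees} $c$ and the slot is \emph{occupied}; otherwise it is \emph{free}. We also say that $c$ is occupied or free at $v$. A colour is \emph{available} for $e$ if it lies in $L(e)$ and is free at every vertex of $e$.

Let $N_c(v):=\{w: vw\in G,\ c\in L(vw)\}$ and $d_c(v):=|N_c(v)|$. The colour $c$ is \emph{$\theta$-heavy} at $v$ if $d_c(v)\ge(1-\theta)n$, and $h_\theta(v)$ is the set of such colours. For $\theta\le1/2$, double counting gives $|h_\theta(v)|\le(1+2\theta)n$, and shows that
\begin{equation}\label{eq:heavy}
\text{at most $2\sqrt\theta n$ graph edges $e$ at $v$ satisfy $|h_\theta(v)\sm L(e)|>\sqrt\theta n$.}
\end{equation}

\section{Preliminaries}\label{sec:pre}

We use the Chernoff bounds for sums of bounded independent random variables. We also use their standard sequential form: if $Z_1,Z_2,\ldots\in[0,b]$ are exposed in turn and their conditional expectations always sum to at most $M$, then
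\begin{equation}\label{eq:conc}
\mathbb P\Big(\sum_i Z_i\ge 2M\Big)\le e^{-M/(3b)}.
\end{equation}
The lists contain at most $n^3$ colours in total, so we can take union bounds over all slots.

\subsection{Results on large edges}

\begin{theorem}[{\cite[Theorems~1.5 and~1.3]{tEFL}}]\label{thm:stab}
Let $1/n\ll\sigma\ll\delta$ and $\Delta(\cH)\le(1-\delta)n$.
\begin{enumerate}[\rm(i)]
\item If at most $(1-\delta)n$ edges have size $(1\pm\delta)\sqrt n$, then $\chi'_\ell(\cH)\le(1-\sigma)n$.
\item If $\cH$ is not a projective plane, then $\chi'_\ell(\cH)\le n-1$.
\end{enumerate}
\end{theorem}

\begin{lemma}[{\cite[Lemma~5.1]{EFL}}]\label{lem:fpp}
Let $1/n\ll\delta\ll1$. If all edges of $\cH$ have size at least $(1-\delta)\sqrt n$, then $\cH$ can be partitioned into at most $n$ matchings, each with at most two edges.
\end{lemma}

The next lemma is a consequence of the reordering lemma~\cite[Lemma~6.2]{EFL}, applied with $\tau=1-\alpha$ and $K=14/\alpha$.

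\begin{lemma}\label{lem:reorder}
Let $1/r,\beta\ll\alpha<1$. If $\cH$ has volume at most $\beta$ and all its edges have size at least $r$, then $\cH$ is $\alpha n$-degenerate.
\end{lemma}

\subsection{Two colouring theorems}

The following extension of Kahn's theorem~\cite{K96} is the case of~\cite[Theorem~1.3]{KKO} in which all the graphs are cliques.

\begin{theorem}[Kelly, K\"uhn and Osthus]\label{thm:kko}
Let $1/D\ll1/r,\xi$. Suppose that each edge of a linear hypergraph has size at most $r$ and has a list of at least $(1+\xi)D$ colours. If each colour lies in at most $D$ lists at each vertex, then the edges can be properly coloured from their lists.
\end{theorem}

\begin{corollary}\label{cor:nibble}
Let $1/n\ll1/r,1/M,\xi$, and suppose all edges of $\cH$ have size at most $r$. For $c\in L(e)$ let $x(e,c)\in[0,M/n]$. Suppose $\sum_cx(e,c)\ge1-\xi$ for each edge $e$, and $\sum_{e\ni v}x(e,c)\le1-2\xi$ for each slot $(v,c)$. Then all edges can be coloured using only pairs $(e,c)$ with $x(e,c)>0$.
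\end{corollary}
\begin{proof}
Keep each $c\in L(e)$ independently with probability $x(e,c)n/M$. By the Chernoff bounds, Theorem~\ref{thm:kko} applies to the resulting lists with high probability.
\end{proof}

\begin{theorem}[{Casselgren and Pham~\cite[Theorem~1.1]{CP}}]\label{thm:cp}
There is $\alpha>0$ such that the following holds whenever $4$ divides $p$. Take a partial proper edge-colouring of $K_p$ with $p-1$ colours, with at most $\alpha p$ coloured edges at each vertex and of each colour. Forbid at most $\alpha p$ colours on each uncoloured edge, so that each colour is forbidden on at most $\alpha p$ edges at each vertex. Then the colouring extends to a proper edge-colouring of $K_p$ with these $p-1$ colours in which no edge receives a forbidden colour.
\end{theorem}

\subsection{Matchings}

We often use the following consequence of Hall's theorem (see~\cite[Proposition~9.1]{EFL}).

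\begin{proposition}\label{prop:hall}
A bipartite graph with parts $A$ and $B$, where $|A|\le|B|$, has a matching covering $A$ if the minimum degrees in the two parts sum to at least $|A|$.
\end{proposition}

The next lemma lets us colour many stars simultaneously.

\begin{lemma}[Star lemma]\label{lem:star}
Let $1/n\ll\alpha$, $a:=\alpha n$ and $U\subseteq V$. For $u\in U$, let $\Gamma_u$ be a bipartite graph between a set $N_u\subseteq V$ and a set $S_u$ of at most $2n$ colours. Suppose that $\Gamma_u$ has a matching covering $N_u$ after the deletion of any subgraph of maximum degree at most $2a$. Suppose also that for all $u\in U$, $w\in N_u$ and $c\in S_u$,
\[
\sum_{u'\ne u:\ w\in N_{u'}}|S_u\cap S_{u'}|\le \frac{a^2}2\qquad\text{and}\qquad\sum_{u'\ne u:\ c\in S_{u'}}|N_u\cap N_{u'}|\le \frac{a^2}2.
\]
Then there are matchings $M_u\subseteq\Gamma_u$ covering $N_u$ such that no slot $(w,c)$ lies in two of them.
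\end{lemma}
\begin{proof}
Consider the vertices $u$ in turn. If the slots chosen so far form a graph of maximum degree greater than $a$ between $N_u$ and $S_u$, stop. Otherwise, find $a$ edge-disjoint matchings in $\Gamma_u$ which cover $N_u$ and avoid these slots, and choose one uniformly as $M_u$.

At each step, each slot is chosen with conditional probability at most $1/a$. Fix $u$ and an element of $N_u\cup S_u$. Each earlier step adds at most one to its degree in the above graph, and the conditional expectations sum to at most $a/2$. By~\eqref{eq:conc}, with high probability we never stop.
\end{proof}

\section{Colouring large edges}\label{sec:large}

We need a colouring of the large edges which leaves many useful slots free. The following lemma defines the absolute constants $\mu$ and $\eta:=\mu/1000$. A colour $c$ is \emph{rare} at $z$ if $d_c(z)<\eta n$. Given $r$, an edge is \emph{large} if its size exceeds $r$, and $f(v)$ is the number of large edges at $v$. Note that $f(v)\le n/(r-1)$ and $f(v)\le t(v)/(r-2)$.

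\begin{lemma}[Large edge lemma]\label{lem:large}
There is $\mu\in(0,1)$ such that the following holds for $1/n\ll1/r\ll\mu$. Let $W\subseteq V$ with $|W|\ge n^{0.99}$. Then there is a colouring $\phi$ of the large edges with the following properties.
\begin{enumerate}[\rm(L1)]
\item Every other edge has at least $\mu n$ available colours.
\item All but at most $\sqrt n$ colours are free at $\mu|W|/3$ or more vertices of $W$.
\item Let $d_G(z)\ge0.99n$. Let $B_z$ be the set of colours $c$ which are not rare at $z$ and are free at $\eta^2n$ or more vertices of $N_c(z)$. If $m_z:=n-1-|B_z|$ is positive, then there is a set of at least $\mu m_zn/2$ free slots $(v,c)$, with $c$ rare at $z$ and $v\in N_c(z)$, containing at most $2m_z$ slots at each vertex.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose absolute constants $\sigma\ll\delta'\ll\delta\ll1$, and let $\mu:=\sigma/100$. Call an edge \emph{huge} if its size exceeds $n^{0.8}$. By linearity and inclusion--exclusion, there are at most $2n^{0.2}$ huge edges, and their sizes sum to at most $1.001n$. For a set $S$ of slots, let $j(S)$ be the largest number of its slots at one vertex, and let $\hg(S)$ be the number of its slots occupied by huge edges.

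Let $\cS$ be any family of at most $n^5$ sets of slots. We first find $\phi$ satisfying (L1) such that
\begin{equation}\label{eq:free}
\text{each $S\in\cS$ contains at least $\mu(|S|-\hg(S))-j(S)n^{0.95}$ free slots.}
\end{equation}
It suffices to find $\alpha\in\{\sigma,\delta\}$ and a colouring $\phi_0$ of some large edges, including all huge ones, such that
\begin{enumerate}[(i)]
\item every uncoloured edge has at least $\alpha n/2$ available colours,
\item the uncoloured large edges are $\alpha n/10$-degenerate, and
\item each $S\in\cS$ contains at least $2\mu(|S|-\hg(S))-j(S)n^{0.94}$ free slots.
\end{enumerate}
Indeed, split the colours not used on huge edges randomly into three classes, so that every uncoloured edge has at least $\alpha n/7$ available colours in each. Colour the remaining large edges greedily from the first class, and again from the second. For each of these edges, choose one of its two colours independently and uniformly. The result is proper, and the third class gives (L1). Each free slot stays free with probability at least $1/2$, and each choice affects at most $2n^{0.8}$ slots. Since $|S|\le j(S)n$, the Chernoff bounds give~\eqref{eq:free}.

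\case{1}{At most $(1-\delta')n$ edges have size $(1\pm\delta')\sqrt n$.}
Reserve a random set of colours, so that each list has between $\sigma n/2$ and $0.9\sigma n$ reserved colours. Give the huge edges distinct unreserved colours. By Theorem~\ref{thm:stab}(i), we can colour the other large edges with the remaining unreserved colours. Now uncolour each large edge which is not huge independently with probability $\sigma/50$. An edge $e$ meets at most $|e|n/(|e|-1)\le2n$ edges of size at least $|e|$. So with high probability (i)--(iii) hold for $\alpha=\sigma$.

\case{2}{More than $(1-\delta')n$ edges have size $(1\pm\delta')\sqrt n$.}
The other edges have volume at most $3\delta'$. Let $\phi_0$ colour the set $\cF$ of edges of size at least $(1-\delta)\sqrt n$, in a way specified below. By volume, $|\cF|\le(1+3\delta)n$, and at most $6\delta'n$ edges of $\cF$ do not have size $(1\pm\delta')\sqrt n$. So an edge outside $\cF$ meets at most
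\[
(1-\delta)\sqrt n\cdot\frac n{(1-\delta')\sqrt n-1}+6\delta'n\le(1-0.9\delta)n
\]
edges of $\cF$. This gives (i) for $\alpha=\delta$, and Lemma~\ref{lem:reorder} gives (ii).

Partition $\cF$ as in Lemma~\ref{lem:fpp}, and split pairs while there are fewer than $n$ classes. At most $3\delta n$ pairs remain. At each of the following steps, we choose a colour uniformly from the permitted colours which have not yet been used at all. First give a common colour to each pair whose lists share at least $n/2$ colours. Then colour the classes of size one. At most $n$ colours have been used, so each remaining pair has an edge with more than $n/4$ unused colours in its list. Set one such edge aside from each pair, colour their partners, and finally colour the edges set aside.

Each step in the first and last stages has at least $n/5$ options. In the other two stages, the $i$th step overall has $i\le n$ and at least $n-i+1$ options. In a step with $m$ options, edges which are not huge occupy at most $2n^{0.8}$ slots of $S$, and at most $2n^{0.8}j(S)/m$ in conditional expectation. The values $1/m$ sum to $O(\log n)$. By~\eqref{eq:conc}, with high probability these edges occupy at most $j(S)n^{0.9}$ slots of each $S\in\cS$. This gives (iii).

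\medskip
It remains to choose $\cS$. Take all sets $W\times\{c\}$ and $S_{z,c}:=N_c(z)\times\{c\}$. For each $z\in V$ and $j\in[n]$, take also a set $S^j_z$ which, for each graph edge $zv$, contains the slots $(v,c)$ for $j$ of the colours $c\in L(zv)$ that are rare at $z$, or for all of them if there are fewer.

Then (L2) holds, since only colours of huge edges can be exceptions. For (L3), let $\Lambda$ be the set of colours which are neither rare at $z$ nor in $B_z$. For $c\in\Lambda$, \eqref{eq:free} gives $|S_{z,c}|-\hg(S_{z,c})\le2\eta^2n/\mu\le|S_{z,c}|/500$. Let $j:=m_z+1$. Every list has at least $j$ colours outside $B_z$, so
\[
|S_z^j|-\hg(S_z^j)\ge0.99jn-\sum_{c\in\Lambda}|S_{z,c}|-\hg(S_z^j)\ge0.99jn-1.01n\ge0.9m_zn.
\]
By~\eqref{eq:free}, the free slots of $S_z^j$ satisfy (L3).
\end{proof}

\section{Using colours outside the palettes}\label{sec:pal}

We use Galvin's argument~\cite{Gal} in the following form. (It was adapted to lists of varying sizes in~\cite{BKW}.)

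\begin{proposition}\label{prop:kernel}
Let $F$ be a bipartite graph with lists $L^*(e)$, in which each vertex has a linear order of preference on its edges. Then some edges of $F$ can be properly coloured from their lists so that, for each uncoloured edge $e$, every colour in $L^*(e)$ appears on an edge which one of the ends of $e$ prefers to $e$.
\end{proposition}
\begin{proof}
For each colour $c$ in turn, use $c$ on a stable matching~\cite{GS} of the uncoloured edges whose lists contain $c$.
\end{proof}

Suppose that a vertex $u$ has a set $P_u$ of colours, its \emph{palette}, and let $J_u:=n-|P_u|$. The \emph{surplus} $s(u)$ is the number of colours of $P_u$ free at $u$, minus the number of uncoloured edges at $u$. If $u$ sees $g_u$ colours outside $P_u$, then
\begin{equation}\label{eq:surplus}
s(u)=1+t(u)+g_u-J_u.
\end{equation}
In particular, colouring more edges never decreases $s(u)$.

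\begin{lemma}[Palette lemma]\label{lem:palette}
Let $1/n\ll1/r,\kappa\ll\mu$, and let $\phi$ be given by Lemma~\ref{lem:large}. Let $U\subseteq V$. Suppose each $u\in U$ has a palette $P_u$ containing no colour rare at $u$, and that $t(u),J_u\le\kappa n$. Then $\phi$ can be extended by colouring an oriented graph $F\subseteq G$ so that the following hold.
\begin{enumerate}[\rm(P1)]
\item Each arc has its tail $u$ in $U$ and its colour outside $P_u$. Each $u\in U$ has outdegree at most $J_u^+$ and indegree at most $2\kappa n$.
\item Each vertex outside $U$ has indegree at most $3\kappa^{3/2}n$. Each colour is used on at most $2000\kappa n$ arcs with head outside $U$.
\item $s(u)\ge0.9t(u)$ for all $u\in U$.
\item Suppose $j\in[\kappa n]$, and all but at most $j$ vertices $v\in V$ lie in $U$ and satisfy $t(v),J_v\le j$. Then all indegrees are at most $3j$, and $s(u)\ge1+0.9t(u)$ for all but at most $1001j$ vertices $u\in U$.
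\end{enumerate}
\end{lemma}
\begin{proof}
Let $K:=\kappa n$ and $T_i:=\{u\in U:t(u)<10i\}$. Let $i^*\in\{0,\dots,2K\}$ be largest such that $|T_{i^*}|\le1000i^*$. Put $Z:=T_{i^*}$ and $b:=\lceil\sqrt\kappa\, i^*\rceil$.

\step{1}{Colour arcs leaving $Z$.}
We greedily colour arcs from $Z$ to $V\sm Z$, with at most $b$ arcs entering any vertex, until $g_z\ge J_z-1$ for all $z\in Z$. Suppose $Z\ne\varnothing$. At most $|Z|K/b\le1000\sqrt\kappa n$ vertices ever reach indegree $b$. Counting also $Z$ and the heads already used by $z$, at most $2000\sqrt\kappa n$ heads are excluded for $z$ at any time.

Consider the vertices $z\in Z$ in increasing order of $m_z$. Use the slots in (L3) until $z$ sees at least $\min\{m_z,J_z-1\}$ colours which are rare at $z$. Among these slots, at most $4000\sqrt\kappa m_zn$ lie at excluded heads, at most $\eta m_zn$ have a colour already seen by $z$, and at most $|Z|m_z$ others have been occupied in this process. The total is less than $\mu m_zn/2$, so we succeed.

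Next, use colours of $B_z\sm P_z$ at $z$ until $g_z\ge J_z-1$. There are enough, since $|B_z\sm P_z|\ge J_z-1-m_z$ and none of these colours is rare at $z$. Each one not yet seen by $z$ can be used, since $\eta^2n>2000\sqrt\kappa n+|Z|$. Now (P3) holds on $Z$. If $i^*\ge K$, then $Z=U$ and we add no more arcs.

\step{2}{Choose labelled arcs in $U\sm Z$.}
Order $U\sm Z$ by increasing slack, and put its vertices alternately into sets $A$ and $B$. For $i^*<i\le K$, let $H_i:=T_{2i}\sm Z$. The choice of $i^*$ gives $|H_i|>1000i$, and each vertex of $H_i$ has fewer than $40i$ non-neighbours in $G$.

Consider the values of $i$ in increasing order. If $|H_i|$ is odd, then $A\cap H_i$ is the larger side, and we omit from it a vertex $y_i$ which has not been omitted before, with $J_{y_i}$ as small as possible. By Proposition~\ref{prop:hall}, there are two perfect matchings in $G$ between the two sides, edge-disjoint from each other and from all earlier matchings. Orient one from $A$ to $B$ and the other from $B$ to $A$, and give their arcs the label $i$.

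Let $\lambda_u:=\lfloor t(u)/10\rfloor$. Keep an arc with tail $u$ and label $i$ if and only if $\lambda_u<i\le J_u$. If $u\in U\sm Z$ and $\lambda_u<i\le J_u$, then $i>i^*$ and $u\in H_i$. So $u$ has an out-arc with label $i$ unless $u=y_i$. Let $Y:=\{y_i:i\le J_{y_i}\}$.

Let $i_0$ be least such that $v\in H_{i_0}$. Then $f(v)<i_0/2$ and $b\le\lceil i^*/2\rceil\le i_0/2$, so fewer than $i_0$ edges at $v$ are already coloured. The in-arcs at $v$ have distinct labels, all at least $i_0$. Hence, for $i\ge i_0$,
\begin{equation}\label{eq:head}
\text{at most $i-1$ edges at $v$ are already coloured or are in-arcs with label less than $i$.}
\end{equation}

\step{3}{Apply the kernel method.}
Let each vertex prefer its in-arcs, by increasing label, and then its out-arcs, by decreasing label. For an arc with tail $u$, let $L^*$ consist of its available colours outside $P_u$. Apply Proposition~\ref{prop:kernel}, and let $F$ consist of all arcs coloured now or in Step~1.

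Let $u\in U\sm Z$. We claim that $g_u\ge J_u-\lambda_u-\mathbf 1_{u\in Y}$. This is clear if all out-arcs of $u$ are coloured. Otherwise, let $uv$ be its uncoloured out-arc with the least label $i$. There are at least $J_u$ colours in $L(uv)\sm P_u$. By~\eqref{eq:head} and Proposition~\ref{prop:kernel}, all but at most $i-1$ of them are seen by $u$ on edges other than its out-arcs with label at most $i$. The out-arcs with label less than $i$ carry at least $i-1-\lambda_u-\mathbf 1_{u\in Y}$ further colours outside $P_u$. This proves the claim.

By~\eqref{eq:surplus}, we obtain (P3), and $s(u)\ge1+0.9t(u)$ for $u\notin Y\cup Z$. Properties (P1) and (P2) follow from the construction. In the setting of (P4), we have $i^*<j$, so $|Z|\le1000j$ and $b\le j$. Moreover $J_{y_i}\le j$ for $i>j$, so $|Y|\le j$. Finally, at most $j$ vertices have out-arcs with label greater than $j$, so all indegrees are at most $3j$.
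\end{proof}

When $\cH$ is very close to $K_n$, we also need an exact bound on the total surplus.

\begin{lemma}\label{lem:total}
In the setting of Lemma~\ref{lem:palette}, suppose that $U=V$ and at least $0.99n$ vertices have slack $0$. Suppose that $P_u=\{c\in C:d_c(u)\ge n/100\}$ for all $u$, where $|C|\le(1+\kappa)n$ and each colour of $C$ lies in all but at most $\kappa n$ palettes. Then we can choose $F$ and its colouring so that \textup{(P1)} holds with $J_u^++1$ in place of $J_u^+$, all surpluses are non-negative, all but at most $2\kappa n$ are positive, and $\sum_us(u)\ge|C|$.
\end{lemma}
\begin{proof}
We follow the previous proof. Now $Z=\varnothing$, and every $H_i$ contains all vertices of slack $0$.

Suppose first that $P_v=C$ for at least $0.6n$ vertices $v$. Then every $y_i$ is such a vertex, so $|Y|\le(n-|C|)^+$. This suffices if $|C|\le n$. If $|C|>n$, then all surpluses are positive, and $s(v)\ge1+|C|-n$ whenever $P_v=C$. This again suffices.

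Otherwise, one of $A$ and $B$ contains a set $Q$ of at least $0.19n$ vertices $v$ of slack $0$ for which there is a colour $a_v\in C\sm P_v$. For each $v\in Q$, all but at most $0.02n$ vertices $u$ satisfy $a_v\in P_u\sm L(uv)$, and hence $|L(uv)\sm P_u|\ge J_u+1$. So we can choose $2K+2$ vertices $u$ of slack $0$ on the other side, each satisfying this inequality for at least half of the vertices $v\in Q$.

Replace $J_u$ by $J_u+1$ for the chosen vertices, use labels up to $K+1$, and never take a chosen vertex as $y_i$. In each matching in which the chosen vertices are tails, first match them greedily to vertices $v$ as above, and then apply Proposition~\ref{prop:hall}. Step~3 now gives surplus at least $2$ at each chosen vertex. Since $|Y|\le K+1$, the total surplus is at least $n+K+1\ge|C|$.
\end{proof}

\section{Loose and tight lists}\label{sec:str}

Given weights $x(e,c)$ for $e\in G$ and $c\in L(e)$, define the \emph{load} of a slot $(v,c)$ to be
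\[
\sum_{w\in N_c(v)}x(vw,c)+\frac{n-d_G(v)-t(v)/2}{n}.
\]
The second term is an allowance for the hyperedges at $v$. Suppose all weights at $v$ equal $1/n$, and $1/n\ll\theta$. By considering whether $t(v)\ge\theta n/4$, we see that
\begin{equation}\label{eq:load}
\text{the load of $(v,c)$ is at most $1-t(v)/(2n)$, and is at most $1-\theta/8$ if $c\notin h_\theta(v)$.}
\end{equation}

\begin{definition}[Loose lists]
We call $L$ \emph{$\gamma$-loose} if there are a set $W$ of at least $\gamma n$ vertices and weights $x(e,c)\in[0,2/n]$, summing to $1$ on each graph edge, such that $x(e,c)=1/n$ unless $e\subseteq W$, and every slot at $W$ has load at most $1-\gamma$.
\end{definition}

\begin{definition}[Tight lists]
Call a colour \emph{$\eps$-thin} if it lies in the lists of at most $\eps n^2$ graph edges. We call $L$ \emph{$\eps$-tight} if there are a set $X_0$ of at most $\eps n$ vertices and sets of colours $C$ and $D_v$ ($v\notin X_0$) such that the following hold, where $k:=(n-|C|)/2$.
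\begin{enumerate}[(T1)]
\item Each colour of $C$ is $\eps$-heavy at all but at most $\eps n$ vertices. All but at most $\eps n$ of the other colours are $\eps$-thin.
\item If $v\notin X_0$, then $t(v)\le\eps n$, $|C\sm h_\eps(v)|\le\eps n$, and $D_v$ consists of $k\pm\eps n$ colours which are $\eps$-thin and $\eps$-heavy at $v$.
\item If $u\notin X_0$, then all but at most $\eps n$ vertices $v\notin X_0$ satisfy $uv\in G$ and $|(C\cup D_u\cup D_v)\sm L(uv)|\le\eps n$.
\end{enumerate}
\end{definition}

Note that $-\eps n\le k\le n/2$, and that $C\cap D_v=\varnothing$ for small $\eps$.

\begin{lemma}[Structure lemma]\label{lem:structure}
Let $1/n\ll\gamma\ll\eps\ll1$. Then $L$ is $\gamma$-loose or $\eps$-tight.
\end{lemma}
\begin{proof}
Choose $\gamma\ll\theta\ll\alpha\ll\beta\ll\eps$, write $h:=h_\theta$, and suppose $L$ is not $\gamma$-loose. By~\eqref{eq:load}, fewer than $\gamma n$ vertices have slack at least $2\gamma n$. So $G$ misses $O(\gamma)n^2$ pairs.

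There is no subgraph $G^*\subseteq G$ on at least $\alpha n$ vertices with numbers $y(e,c)\in[-1,1]$, for $e\in G^*$ and $c\in L(e)$, such that
\begin{equation}\label{eq:perturb}
\sum_cy(e,c)\ge0\ \text{ for all $e\in G^*$,}\qquad\sum_{e\ni v}y(e,c)\le-\alpha^3n\ \text{ for all $v\in V(G^*)$ and $c\in h(v)$.}
\end{equation}
Indeed, we could then use the weights $(1+\theta y(e,c)/16)/n$ on $G^*$, scaled down to sum to $1$ on each edge. By~\eqref{eq:load}, every slot at $V(G^*)$ would have load at most $1-\theta\alpha^3/16\le1-\gamma$.

Suppose that at least $\alpha n^2$ graph edges $uv$ have $\alpha n$ or more colours outside $h(u)\cup h(v)$ in their lists. These edges contain a graph $G^*$ of minimum degree at least $\alpha n$. Taking $y=1$ on these colours and $y=-\alpha$ on the others gives~\eqref{eq:perturb}, a contradiction. Put $L(uv):=\varnothing$ if $uv\notin G$. It follows that, averaging over $(u,v)\in V^2$,
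\begin{equation}\label{eq:avg}
\mathbb E\,|L(uv)\,\triangle\,(h(u)\cup h(v))|=O(\alpha)n.
\end{equation}

Let $a_c$ be the proportion of vertices $v$ with $c\in h(v)$, and define the matrix $\Phi$ by $\Phi_{vc}:=\mathbf 1_{c\in h(v)}-a_c$. Let $E_{uv}:=n-|h(u)\cup h(v)|$, so that $|h(u)\cap h(v)|=|h(u)|+|h(v)|-n+E_{uv}$. If $\Pi$ is the projection onto the vectors in $\mathbb R^V$ with sum zero, then $\Phi\Phi^{T}=\Pi E\Pi$. By~\eqref{eq:avg}, the operator and Frobenius norms therefore satisfy
\begin{equation}\label{eq:norm}
\|\Phi\|^2\le\|E\|_F=O(\sqrt\alpha)n^2\qquad\text{and}\qquad\|\Phi\|_F^2\le2n^2.
\end{equation}

Let $M:=\{c:\beta\le a_c\le1-\beta\}$, so $|M|\le2n/\beta$. We claim that $|M|<\beta n$. Suppose not. For $c\in M$, let $z(uv,c)$ be $0$, $a_c$ or $a_c-1$ according as $c$ lies in neither, one or both of $h(u)$ and $h(v)$. For $c\notin M$, let $z(uv,c):=0$. Then $\sum_{v\in V}z(uv,c)=0$ whenever $c\in h(u)$, and for $c\in M$,
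\[
z(uv,c)=a_c^2(1-a_c)-a_c^2(\Phi_{uc}+\Phi_{vc})-(1+a_c)\Phi_{uc}\Phi_{vc}.
\]
Sum this over $c\in M$. The first term contributes at least $\beta^4n$. By~\eqref{eq:norm}, the sums of the other two terms have mean squares $O(\|\Phi\|^2|M|/n)=O(\sqrt\alpha/\beta)n^2$ and $O(\|\Phi\|^2\|\Phi\|_F^2/n^2)=O(\sqrt\alpha)n^2$. Together with~\eqref{eq:avg}, this shows that all but $\alpha^{1/3}n^2$ pairs are graph edges $e$ with $\sum_{c\in L(e)}z(e,c)\ge\beta^4n/2$. These edges contain a graph $G^*$ of minimum degree $(1-O(\alpha^{1/6}))n$. Now $y:=(z-\beta^4/2)/2$ satisfies~\eqref{eq:perturb}, a contradiction.

Let $C:=\{c:a_c>1-\beta\}$ and $D'_v:=\{c\in h(v):a_c<\beta\}$. The averages of $|C\sm h(v)|$ and $|D'_u\cap D'_v|$ are at most $2\beta n$. By~\eqref{eq:avg} and the claim, the average of $|L(uv)\triangle(C\cup D'_u\cup D'_v)|$ is $O(\beta)n$. So if $d_v:=|D'_v|-k$, the average of $|d_u+d_v|$ is $O(\beta)n$. The same holds for $|d_u|$, since $2d_u=(d_u+d_v)+(d_u+d_w)-(d_v+d_w)$.

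A colour outside $C$ which is not $\eps$-thin lies in $L(uv)\sm(C\cup D'_u\cup D'_v)$ for at least $\eps n^2/2$ pairs. Hence there are $O(\beta/\eps)n$ such colours. Delete them from $D'_v$ to obtain $D_v$. Then (T1) holds, and by Markov's inequality (T2) and (T3) hold outside a set $X_0$ of at most $\eps n$ vertices.
\end{proof}

\section{Colouring from loose lists}\label{sec:loose}

In this section,
\[
1/n\ll\zeta\ll\theta\ll\xi\ll\rho\ll\gamma\ll\mu,
\]
and $L$ is $\gamma$-loose, with set $W$ and weights $x$. Write $h:=h_\theta$. Choose $\kappa=\zeta^i$ with $1\le i\le3/\zeta$, and $r:=\mu/(10\kappa)$, such that
\begin{itemize}
\item at most $\zeta n$ vertices $v$ satisfy $\zeta\kappa n<n-|h(v)|\le\kappa n$, and
\item the edges $e$ with $r<|e|\le r/\zeta$ have volume at most $\zeta$.
\end{itemize}
This is possible because each condition fails for at most $1/\zeta$ values of $i$. The second condition gives
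\begin{equation}\label{eq:fsum}
\sum_vf(v)\le\frac{\zeta n^2}{r-1}+\frac{n^2}{r/\zeta-1}=O(\zeta\kappa)n^2.
\end{equation}
Let $U$ be the set of $u\notin W$ with $t(u)\le\kappa n/2$ and $|h(u)|\ge(1-\kappa/2)n$.

\begin{lemma}\label{lem:loose}
Let $B$ be a set of at most $2\sqrt n$ colours, and give each $u\in U$ the palette $P_u:=h(u)\sm B$. Let $\psi$ be a colouring of the large edges and of a graph $F\subseteq G$ such that
\begin{enumerate}[\rm(i)]
\item its restriction to the large edges satisfies \textup{(L1)},
\item each colour outside $B$ is free at $\mu|W|/4$ or more vertices of $W$,
\item $e(F)\le3\zeta\kappa n^2$, $\Delta(F)\le3\kappa n$, and $d_F(v)\le3\kappa^{3/2}n$ for $v\notin U$, and
\item $s(u)\ge0$ for all $u\in U$.
\end{enumerate}
Then $\psi$ extends to all of $\cH$ without further use of the colours in $B$.
\end{lemma}
\begin{proof}
\step{1}{Construct a fractional colouring of the uncoloured edges.}
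Let $Q:=V\sm(U\cup W)$. Consider $v\in Q$ with $t(v)\le\kappa n/2$. On each graph edge $vw$ with $w\in W$, multiply the weights by $1-\theta\kappa/100$, and spread the removed weight evenly over the at least $\kappa n/2$ colours in $L(vw)\sm h(v)$. In total, no load increases by more than $\theta/50$. For $c\in h(v)$, the load of $(v,c)$ decreases by at least $\gamma\theta\kappa/200$. By~\eqref{eq:load}, every slot at any $v\in Q$ now has load at most $1-\theta^2\kappa-t(v)/(4n)$.

Let $b(v):=f(v)+d_F(v)$. Then $b(v)=O(\kappa)n$, and $\sum_vb(v)=O(\zeta\kappa)n^2$ by~\eqref{eq:fsum}. On each uncoloured graph edge, delete the colours which are unavailable or lie in $B$, and rescale the weights to sum to $1$. This increases each load at $v$ by $O(b(v)/n+\zeta\kappa)$. For $v\in Q$ we have $b(v)\le t(v)/(r-2)+3\kappa^{3/2}n$.

An uncoloured hyperedge $e$ has at least
\[
\max\{\mu n,\ n-|e|n/(r-1)\}-3\kappa n|e|-|B|\ge2n/|e|
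\]
available colours outside $B$, as one sees by considering whether $|e|\ge4/\mu$. Spread weight $1$ evenly over them. By~\eqref{eq:slack}, the hyperedges put weight at most $(n-d_G(v)-t(v)/2)/n$ on each slot at $v$.

Thus the total weight on a slot is at most $1-\theta^2\kappa/2$ at $Q$, and at most $1-\gamma/2$ at $W$. At a vertex of $U$, each graph edge contributes at most $(1+O(\kappa))/n$ to a slot, and the hyperedges contribute $O(\kappa)$.

\step{2}{Choose a reservoir and colour all other edges.}
Call a graph edge $uw$ with $u\in U$ and $w\in W$ \emph{good} if $uw\notin F$ and $|P_u\sm L(uw)|\le\sqrt\theta n$. By~\eqref{eq:heavy}, $u$ has good edges to all but $3\sqrt\theta n$ vertices of $W$. Put each good edge at $u$ into a graph $R$ with probability $p_u\le2\rho/\gamma$, chosen so that $\mathbb E\,d_R(u)=(\rho+\xi)n$. Reserve each slot at $v$ with probability $\rho_v$, which equals $\rho$ on $U$, $\gamma/10$ on $W$, and $0$ on $Q$. All these choices are independent.

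Set the weight of $(e,c)$ to zero if $e\in R$ or if $(v,c)$ is reserved for some $v\in e$. Otherwise divide it by $\prod_{v\in e}(1-\rho_v)$. Each uncoloured edge outside $R$ still has expected weight $1$. An unreserved slot at $U$ has expected weight at most $(1-\rho-\xi)/(1-\rho)+O(\kappa)$, so every unreserved slot has expected weight at most $1-\theta^2\kappa/2$. By linearity, these weights are sums of independent terms. So with high probability Corollary~\ref{cor:nibble} extends $\psi$ to $\cH-R$ without using reserved slots or colours of $B$. Call any extension with this property \emph{valid}.

For $u\in U$, let $N_u:=N_R(u)$. Let $S_u$ be the set of $c\in P_u$ such that $(u,c)$ is reserved and is free under $\psi$. Let $\Gamma_u$ join $w\in N_u$ to $c\in P_u$ if $c\in L(uw)$ and $(w,c)$ is reserved and is free under $\psi$. By (ii) and the Chernoff bounds, we may also assume the following.
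\begin{enumerate}[(R1)]
\item $|N_u|\le(\rho+2\xi)n$ and $|S_u|\ge(\rho-\xi)n$.
\item In $\Gamma_u$, each $w\in N_u$ has at least $\gamma^2\rho n$ neighbours in $S_u$, and each $c\in P_u$ has at least $\gamma^2\rho n$ neighbours.
\item Any $N'\subseteq N_u$ and $S'\subseteq S_u$ of size at least $\gamma^3\rho n$ span at least $\gamma|N'||S'|/20$ edges of $\Gamma_u$.
\item Each vertex lies in at most $3\rho n/\gamma$ sets $N_u$, and each colour in at most $2\rho n$ sets $S_u$. For $u\ne u'$, we have $|S_u\cap S_{u'}|\le2\rho^2n$ and $|N_u\cap N_{u'}|\le5\rho^2n/\gamma^2$.
\end{enumerate}
(For (R3), condition on $N_u$ and $S_u$. Each of the at most $2^{3n}$ pairs of sets then fails with probability exponentially small in $n^2$.)

\step{3}{Balance the unreserved free colours.}
By (iv), in any valid extension at least $|N_u|$ colours of $P_u$ are free at $u$. So we can choose a set $E_u\subseteq P_u\sm S_u$ of $(|N_u|-|S_u|)^+\le3\xi n$ colours free at $u$. Let $m_c$ be the number of sets $E_u$ containing $c$. Choose the valid extension and the sets $E_u$ to minimise first the number of free slots $(u,c)$ with $u\in U$ and $c\in P_u$, and then $\sum_cm_c^2$.

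We claim that $m_c\le\xi^{1/3}n$ for all $c$. Suppose not, and let $c\in E_u$. For at least $m_c/2$ vertices $u'$, we have $c\in E_{u'}$, $uu'\in G-F$ and $c\in L(uu')$. Let $c'$ be the colour of such an edge $uu'$, and recolour it with $c$. The first minimality condition gives $c'\in P_u\cap P_{u'}$. We may therefore replace $c$ by $c'$ in $E_u$ and $E_{u'}$, and the second condition gives $m_{c'}\ge m_c-2$. These colours $c'$ are distinct, so $3\xi n^2\ge m_c(m_c-2)/2$, a contradiction.

\step{4}{Colour the reservoir.}
For each $u\in U$ and $c\in E_u$, use $c$ on an uncoloured edge $uw$ with $wc\in\Gamma_u$, where $(w,c)$ is still free and $w$ has been chosen fewer than $\sqrt\xi n$ times. This is possible by (R2), since at most $2\xi^{1/3}n$ choices are excluded. Delete each such $w$ from $N_u$, delete the newly occupied slots from all graphs $\Gamma_{u'}$, and restrict each $\Gamma_u$ to $N_u\cup S_u$. Now $|N_u|\le|S_u|$.

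Let $a:=\gamma^5\rho n$, and delete from $\Gamma_u$ any subgraph of maximum degree at most $2a$. By (R2) and (R3), the remaining graph has minimum degree at least $\gamma^3\rho n$, and has an edge between any two sets of this size on opposite sides. A set $N'\subseteq N_u$ violating Hall's condition and its non-neighbourhood in $S_u$ would both have at least this size. So there is a matching covering $N_u$. By (R4), the sums in Lemma~\ref{lem:star} are at most $10\rho^3n^2/\gamma^2\le a^2/2$. The matchings given by that lemma colour the rest of $R$.
\end{proof}

\begin{corollary}\label{cor:loose}
If $1/n\ll\gamma\ll1$ and $L$ is $\gamma$-loose, then $\cH$ can be coloured from $L$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:large}, and let $B$ be the set of exceptions in (L2). Then apply Lemma~\ref{lem:palette} with $P_u=h(u)\sm B$. The choice of $\kappa$ gives $\sum_{u\in U}J_u^+\le3\zeta\kappa n^2$. So (L1), (L2) and (P1)--(P3) give the hypotheses of Lemma~\ref{lem:loose}.
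\end{proof}

\section{Completing colourings of almost complete graphs}\label{sec:comp}

\begin{definition}[$\alpha$-complete systems]
Let $G'$ be a graph with arbitrary lists $L'(e)$, let $C$ be a set of colours, and let $C_v\subseteq C$ for $v\in V(G')$. This system is \emph{$\alpha$-complete} if $|V(G')|,|C|=(1\pm\alpha)n$ and each of the following is at most $\alpha n$:
\begin{itemize}
\item the number of non-neighbours of any vertex, and all of $|C\sm C_v|$ and $|C\sm L'(e)|$;
\item for $c\in C$, the number of vertices $v$ with $c\notin C_v$;
\item for $c\in C_v$, the number of edges $e$ at $v$ with $c\notin L'(e)$.
\end{itemize}
A colour is \emph{even} or \emph{odd} according to the number of sets $C_v$ containing it.
\end{definition}

The gadgets in the next proof are in the spirit of the transformers of Barber, K\"uhn, Lo and Osthus~\cite{BKLO}.

\begin{lemma}[Completion lemma]\label{lem:complete}
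Let $1/n\ll\alpha\ll1$. Consider an $\alpha$-complete system in which $|C_v|=d_{G'}(v)$ for all $v$ and every colour is even. Then $G'$ can be coloured from $L'$ so that each vertex $v$ sees exactly the colours of $C_v$.
\end{lemma}
\begin{proof}
We can remove a vertex $v$ by matching its edges $vw$ to the colours of $C_v$, with $vw$ receiving a colour in $L'(vw)\cap C_w$ (Proposition~\ref{prop:hall}). We can remove a colour $c$ by using it on a perfect matching of $\{v:c\in C_v\}$ (Dirac's theorem). In both cases we delete the coloured edges, and delete their colours from the sets at their ends. This preserves the degree and parity conditions. After $O(\alpha)n$ such operations, we have an $O(\alpha)$-complete system with a set $V'$ of $p$ vertices and with $p-1$ colours, where $4$ divides $p$.

Let $K$ be the graph on $V'\cup C$ consisting of all pairs which meet $V'$. A \emph{triple} is a triangle $uvc$ with $u,v\in V'$ and $c\in C$. It is \emph{forbidden} if $uv\in G'$ and $c\in(C_u\cap C_v)\sm L'(uv)$. Each edge of $K$ lies in $O(\alpha)n$ forbidden triples. Let $Q$ consist of the non-edges of $G'$ and the pairs $vc$ with $c\notin C_v$. We must decompose $K-Q$ into triples which are not forbidden.

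In $Q$, each colour has even degree, and each $v\in V'$ has equally many neighbours in $V'$ and in $C$. Pair the edges at each colour arbitrarily, and pair edges of different kinds at each $v\in V'$. This splits $Q$ into closed trails $z_1\dots z_{3m}$ in which $z_i\in C$ exactly when $3$ divides $i$.

For each trail we define an abstract gadget, with indices modulo $3m$. Treat its positions $z_i$ as distinct vertices, and add a cycle $z'_1\dots z'_{3m}$. Add also a chain of $m$ directed triangles, each labelled $0,1,2$ cyclically, in which consecutive triangles share one vertex with the same label and no vertex lies in three triangles. Let $z''_1\dots z''_{3m}$ be a directed Euler tour of the chain in which $z''_i$ has label $i$ modulo $3$. Define
\[
\text{\emph{white} triangles }\ z'_{i-1}z_iz'_i,\ \ z''_{i-1}z'_iz''_i\qquad\text{and \emph{black} triangles }\ z_iz_{i+1}z'_i,\ \ z'_iz'_{i+1}z''_i.
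\]
The triangles of the chain are also black. The white triangles are edge-disjoint from each other and from the trail, and the black triangles decompose the union of the trail and the white triangles. Declare $z'_i$ to be a colour if $i\equiv1$, and $z''_i$ to be a colour if $i\equiv2\pmod3$. Then every white or black triangle contains exactly one colour. The gadget has maximum degree at most $8$.

There are $O(\alpha)n^2$ new vertices in all gadgets together. Map them one at a time to elements of $V'$ or $C$, according to their type, subject to the following conditions.
\begin{itemize}
\item The image has been used fewer than $\sqrt\alpha n$ times, and differs from the images of the vertices already mapped within distance two in the gadget.
\item The resulting new edges lie outside $Q$ and have not been used before.
\item No white triangle is mapped to a forbidden triple.
\end{itemize}
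The edges used always form a graph of maximum degree $O(\sqrt\alpha)n$. So only $O(\sqrt\alpha)n$ images are excluded at each step, and the process succeeds.

The black triples define a partial proper edge-colouring of $K_p$ with $O(\sqrt\alpha)n$ edges at each vertex and of each colour. By Theorem~\ref{thm:cp}, the rest of $K$ decomposes into triples which are not forbidden. Together with the white triples, these decompose $K-Q$.
\end{proof}

\begin{corollary}\label{cor:complete}
Let $1/n\ll\alpha\ll\nu\le1$. Consider an $\alpha$-complete system and a set $C_0\subseteq C$ of at least $\nu n$ colours which contains all odd colours. Suppose that the numbers $s(v):=|C_v|-d_{G'}(v)$ are non-negative, all but at most $\alpha n$ are positive, and $\sum_vs(v)\ge|C_0|$. Then $G'$ can be coloured from $L'$ so that each vertex $v$ sees a subset of $C_v$ containing $C_v\sm C_0$.
\end{corollary}
\begin{proof}
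Let $S:=\sum_vs(v)$, and let $T$ be the number of odd colours. Then $S\equiv T\pmod2$. We repeatedly choose $v$ with $s(v)$ largest, and delete a colour of $C_0$ from $C_v$. First do this until $S=|C_0|$. At this point $S\ge T$ and $\sum_v(s(v)-1)^+\le3\alpha n$. Continue until $S=T$, now deleting an even colour whenever $T<|C_0|/2$. Each deletion decreases $S-T$ by $0$ or $2$, so we do reach $S=T$. In the second stage, $S+T\ge|C_0|$ until $T$ first reaches $|C_0|/2$, and afterwards $T\ge|C_0|/2-1$. So we end with $S=T\ge\nu n/3$.

Initially $s(v)=O(\alpha)n$, so at least $\nu n/3$ colours are eligible at each step. By always taking one which has been deleted least often, we delete each colour $O(\alpha/\nu)n$ times.

Now take $s(v)$ copies of each vertex $v$, and join them to the odd colours in $C_v$. Every vertex of this balanced bipartite graph has $O(\alpha/\nu)n$ non-neighbours on the other side, so there is a perfect matching. Delete the matched colours from the corresponding sets $C_v$, and apply Lemma~\ref{lem:complete}.
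\end{proof}

\section{Colouring from tight lists}\label{sec:tight}

\begin{lemma}\label{lem:tight}
Let $1/n\ll\eps_0\ll\nu\ll1$, and let $L$ be $\eps_0$-tight. Suppose that either all sets $D_v$ are empty \textup{(Type~1)}, or $k\ge\nu n$ \textup{(Type~2)}. Then $\cH$ can be coloured from $L$.
\end{lemma}
\begin{proof}
Fix an absolute constant $r$ with $1/r\ll\mu$. Let $\eps:=\eps_0^{1/3}$, and choose
\[
\eps\ll\theta\ll\beta\ll\kappa\ll\alpha\ll\nu.
\]

\step{1}{Colour the large edges.}
Apply Lemma~\ref{lem:large} with $W=V$. At most $\sum_vt(v)\le2\eps_0n^2$ slots are occupied. Call a colour \emph{crowded} if it is now occupied at more than $\sqrt{\eps_0}n$ vertices. Delete the at most $2\sqrt{\eps_0}n$ crowded colours from $C$ and from all $D_v$, and update $k$. Then (T1)--(T3) hold for $\eps$, and the type is unchanged. From now on, \emph{thin} means $\eps$-thin.

\step{2}{Classify the vertices.}
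For $x\in X_0$, an \emph{outer edge} at $x$ is a graph edge $xv$ with $v\notin X_0$. Its \emph{cheap} colours are those in $L(xv)\sm(C\cup D_v)$, and there are at least $k-\eps n$ of them. Call $x$ \emph{normal} if $t(x)\le\beta n$ and there is a set $D$ of at most $k+5\beta n$ colours such that all but at most $5\beta n$ outer edges at $x$ have at most $\beta n$ cheap colours outside $D$. All vertices outside $X_0$ are also normal. Let $V'$ be the set of normal vertices, $X:=V\sm V'$, and $X_1:=\{x\in X:t(x)>\beta n\}$.

Consider a normal $x\in X_0$, with $D\cap C=\varnothing$ without loss of generality. For all but $O(\beta)n$ vertices $v$, the pair $xv$ is an outer edge whose list has at least $(1-\beta)n$ colours in $C\cup D\cup D_v$. Since $|C|+|D|+|D_v|\le(1+6\beta)n$, this list misses $O(\beta)n$ colours of that set, and $|D|\ge k-2\beta n$. Hence all but $O(\sqrt\beta)n$ colours of $C\cup D$ are $\sqrt\beta$-heavy at $x$. In Type~2, let $D_x$ consist of the thin, uncrowded colours of $D$ which are $\sqrt\beta$-heavy at $x$. In Type~1, let $D_x:=\varnothing$.

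For $v\in V'$, let $C_v:=\{c\in C:d_c(v)\ge n/100\}$ and $A_v:=C\sm C_v$. An edge $uv$ of $G[V']$ is \emph{typical} if $|(C\cup D_u\cup D_v)\sm L(uv)|\le\kappa n$ and $|D_u\cap D_v|\le\kappa n$. We have the following.
\begin{enumerate}[(N1)]
\item Each colour lies in at most $\eps n$ sets $A_v$, and in at most $3\eps n$ sets $D_v$.
\item If $v\in V'$, then $|D_v|=k\pm O(\sqrt\beta)n$ and $|C\sm h_{\sqrt\beta}(v)|=O(\sqrt\beta)n$. If $v\notin X_0$, then $|A_v|\le\eps n$.
\item Each vertex of $V'$ lies in $O(\beta)n$ atypical edges of $G[V']$.
\end{enumerate}

Call $x\in X$ \emph{rigid} if $t(x)\le\theta^2n$ and $|h_\theta(x)|\ge(1-\theta^2)n$. Its palette $P_x$ consists of the uncrowded colours in $h_\theta(x)$, so $J_x\le2\theta^2n$. We have
\begin{equation}\label{eq:rigid}
|P_x\sm C|>\beta n,
\end{equation}
since otherwise~\eqref{eq:heavy} shows that $x$ is normal, with $D=P_x\sm C$.

For $v\in V'$, define the surplus by
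\[
s(v):=|\{c\in C_v\text{ free at }v\}|+2|\{c\in D_v\text{ free at }v\}|-|\{\text{uncoloured edges at }v\}|,
\]
and let $\Sigma:=\sum_{v\in V'}s(v)$. In Type~1, this is the surplus for the palette $C_v$. With no edges coloured,
\begin{equation}\label{eq:initial}
s(v)=1+t(v)-|A_v|-2(k-|D_v|).
\end{equation}
Colouring an edge at $v$ changes $s(v)$ by $0$ if its colour is in $C_v$, by $-1$ if it is in $D_v$, and by $+1$ otherwise. Our aim is to reach a colouring with $\Sigma\ge|C|$ in which only typical edges are uncoloured.

\step{3}{Create surplus.}
In Type~1, apply Lemma~\ref{lem:palette} to the set $U$ of normal and rigid vertices, with $P_v:=C_v$ for $v\in V'$. Then (P4) applies with $j=3\eps n$. So all surpluses are non-negative, all but $O(\eps)n$ are positive, and
\begin{equation}\label{eq:type1}
\Sigma\ge|C|-O(\eps)n+0.9\sum_{v\in V'}t(v).
\end{equation}
There is one exception: if $X=\varnothing$ and at least $0.99n$ vertices have slack $0$, we use Lemma~\ref{lem:total} instead. Thus $\Sigma\ge|C|$ whenever $X=\varnothing$.

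In Type~2, apply Lemma~\ref{lem:palette} to the rigid vertices only. Let $b(v)$ be the number of edges at $v$ coloured at this point, so $\sum_{v\in V'}(b(v)-f(v))\le2\theta^2n|X|$.

\begin{claim}\label{claim:count}
In Type~2, we can colour at least $\sum_{v\in V'}(k-|D_v|+|A_v|/2-b(v))-\kappa n$ further edges $uv$ of $G[V']$, each with a colour outside $C\cup D_u\cup D_v$. Each thin colour is used on at most $\sqrt\eps n$ of these edges, each vertex lies in at most $\kappa n$ of them, and each vertex outside $X_0$ lies in at most $2\eps^{1/3}n$ of them.
\end{claim}
\begin{proof}[Proof of claim]
Call a colour \emph{suitable} for $uv$ if it is available and lies outside $C\cup D_u\cup D_v$. While possible, but at most $\eps^{1/3}n$ times, choose a new thin colour which is suitable for a matching of $\sqrt\eps n$ uncoloured edges of $G[V']$, and colour this matching. Let $B$ be the set of colours chosen. The required number of edges is at most $O(\eps)n^2$, so we are done if $|B|=\eps^{1/3}n$. Otherwise, no thin colour outside $B$ is suitable for such a matching.

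For $uv\in G[V']$, let
\[
\delta(uv):=|A_u\cap L(uv)|+|A_v\cap L(uv)|+|A_u\cap A_v|+|B\cap L(uv)|,
\]
and let $\delta(u):=\frac1n\sum_v\delta(uv)$. By (N1) and the definition of $A_u$,
\begin{equation}\label{eq:delta}
\sum_u\delta(u)\le0.03\sum_u|A_u|+2\eps n|B|.
\end{equation}
Call $uv$ \emph{good} if it is uncoloured and $\delta(uv)\le10\max\{\delta(u),\delta(v)\}$. Each vertex of $V'$ lies in at least $0.89n$ good edges. Split $V'$ into two equal halves, omitting one vertex if necessary. Let $k_v:=\lceil k\rceil$ on one half and $k_v:=\lfloor k\rfloor$ on the other, and put
\[
j_v:=k_v-|D_v|+|A_v|-b(v)-\lfloor10\delta(v)\rfloor.
\]
A good edge $uv$ between the halves has at least $j_u+j_v$ suitable colours outside $B$. Moreover $j_v\le K:=\kappa n/10$, and $j_v\le3\eps n$ for $v\notin X_0$.

Choose $2K$ edge-disjoint perfect matchings of good edges between the halves. For each $i\in[K]$, orient two of them in opposite directions and give their arcs the label $i$. Keep an arc from $u$ to $v$ with label $i$ if and only if $-j_v<i\le j_u$. At least $\sum_uj_u^+-\sum_vj_v^-=\sum_vj_v$ arcs are kept.

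Let each vertex prefer its out-arcs, by decreasing label, and then its in-arcs, by increasing label. For an arc from $u$ to $v$ with label $i$, the number of arcs preferred to it is at most
\[
(j_u-i)+j_v^++(i-1-j_v^-)=j_u+j_v-1.
\]
So Proposition~\ref{prop:kernel} colours all kept arcs with suitable colours outside $B$. In total we colour at least $\sqrt\eps n|B|+\sum_vj_v$ edges, which suffices by~\eqref{eq:delta}. The degree bounds hold because only vertices of $X_0$ have out-arcs with label greater than $3\eps n$.
\end{proof}

Each edge in the claim adds $2$ to $\Sigma$. Since $|V'|-2\kappa n\ge|C|$ in Type~2, \eqref{eq:initial} gives
\begin{equation}\label{eq:type2}
\Sigma\ge|C|-6\theta^2n|X|+\sum_{v\in V'}(t(v)-3f(v)).
\end{equation}

In both types, rigid vertices now have non-negative surplus, and each vertex of $X$ lies in $O(\theta^2)n$ coloured graph edges. The following also hold, and will continue to hold during Steps~4 and~5.
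\begin{enumerate}[(S1)]
\item Each normal vertex lies in $O(\kappa)n$ coloured edges. If $X\ne\varnothing$, then each vertex outside $X_0$ lies in at most $\omega n$ coloured edges, where $\omega:=3\eps^{1/3}$.
\item There are $O(\sqrt\eps)n^2$ occupied slots, and each colour of $C\cup\bigcup_vD_v$ is occupied at $O(\sqrt\eps)n$ vertices.
\end{enumerate}

\step{4}{Colour the remaining hyperedges, and the graph edges between $X$ and $X_0$.}
Colour the remaining graph edges from $X$ to $X_0$ greedily, avoiding $D_v$ at any normal end $v$. Next colour the remaining hyperedges with at least two vertices in $X$. Then, for each $x\in X$, colour $\beta n$ of the hyperedges $\{x,u,v\}$ with $u,v\in V'$ (or all of them, if there are fewer), avoiding $D_u$ for one of the normal vertices $u$. Call these hyperedges \emph{selected}. Finally colour all other hyperedges in order of decreasing size.

By (L1), when its turn comes a hyperedge $e$ has at least
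\[
\max\Big\{\mu n,\ n-\frac{|e|n}{r-1}\Big\}-O(\kappa)n-\frac n{|e|-1}\ge\frac{\mu n}3
\]
available colours. The term $n/(|e|-1)$ is needed only in the last stage, where it bounds the number of earlier hyperedges of that stage at the at most one vertex of $e\cap X$. So a selected hyperedge has at least $n/3$ choices outside $D_u$. We always choose a colour occupied at the fewest vertices, which is $O(\sqrt\eps)n$ by (S2).

We claim that now
\begin{equation}\label{eq:step4}
\Sigma\ge|C|-O(\theta)n|X|+\beta n|X_1|/6.
\end{equation}
Each $x\in X_1$ has more than $\beta n$ non-neighbours in $G$. In Type~1, no surplus has decreased and $\sum_{v\in V'}t(v)\ge(\beta-\eps)n|X_1|/2$, so~\eqref{eq:step4} follows from Step~3.

In Type~2, each hyperedge coloured in this step costs at most $1$ at each normal vertex. Subtract these costs from $t(v)-3f(v)$. By~\eqref{eq:slack}, what remains is at least one third of the number of vertices which share no edge of size two or three with $v$. Moreover, each selected hyperedge costs at least $1$ less than we have allowed for it. Each $x\in X_1$ either lies in at least $\beta n/5$ selected hyperedges, or shares no edge of size two or three with at least $\beta n/2$ normal vertices. So~\eqref{eq:step4} follows from~\eqref{eq:type2}.

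\step{5}{Colour the outer edges at $X$.}
We treat the vertices $x\in X$ in turn. We show that the remaining edges at $x$ can be coloured so that $\Sigma$ increases by at least $\beta n/2$ if $x\notin X_1$, and decreases by at most $O(\theta)n$ if $x\in X_1$. By~\eqref{eq:step4}, this gives $\Sigma\ge|C|$.

\smallskip
\emph{Suppose that $x$ is rigid.} Call $v$ \emph{good} if $xv$ is an uncoloured outer edge and both $|P_x\sm L(xv)|$ and $|P_x\cap D_v|$ are at most $\sqrt\theta n$. By~\eqref{eq:heavy} and (N1), all but $3\sqrt\theta n$ vertices are good. Colour the other uncoloured edges $xv$ greedily, avoiding $D_v$.

By (S2), only $O(\sqrt\eps)n$ colours are occupied at $n/2$ or more vertices. Suppose that such a colour $c$ lies in $P_x$ and is free at $x$. Hyperedges of colour $c$ cover only $O(\sqrt\eps)n$ vertices. So there is a graph edge $vw$ of colour $c$ such that $v$ and $w$ are good and $c\in L(xv)$. Uncolour $vw$, give $xv$ the colour $c$, and give $xw$ an available cheap colour, which exists by~\eqref{eq:rigid}. No surplus decreases. Repeat this until no such colour $c$ remains.

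Join each uncoloured edge $xv$ to its available colours in $P_x\sm D_v$. Each such edge misses at most $3\sqrt\theta n$ of the colours of $P_x$ free at $x$, and each of these colours is joined to at least $n/3$ edges. Since $s(x)\ge0$, Proposition~\ref{prop:hall} colours all remaining edges at $x$. There are $n-O(\sqrt\theta)n$ of them, and $|P_x\cap C|\le(1+2\theta-\beta)n$. So at least $\beta n/2$ of them receive cheap colours, as required.

\smallskip
\emph{Suppose that $x$ is not rigid.} We first ensure that its edges can be coloured greedily. By (S1), this is automatic if $t(x)>\theta^2n$. Otherwise $|h_\theta(x)|<(1-\theta^2)n$, so we can colour edges at $x$ until it sees $m:=\theta^2n/2$ colours outside $h_\theta(x)$. Each of these colours is missing from the lists of at least $\theta n/2$ uncoloured edges at $x$. So we can choose $\theta n/5$ uncoloured edges at $x$ whose lists each miss at least $\theta m/4>\omega n$ of them. We \emph{postpone} these edges until the end. However the other edges at $x$ are coloured, every edge at $x$ then has an available colour when its turn comes.

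Let $b\le t(x)+O(\theta^2)n$ be the number of edges now coloured at $x$. Give available cheap colours to as many of the uncoloured, non-postponed edges as possible, say to $o$ edges. Then colour further non-postponed edges $xv$ with colours outside $D_v$ while possible. Finally colour the rest greedily. If a non-postponed edge is left after the second stage, then $x$ sees at least $n-k-2\omega n$ colours at that time, so at most $k-t(x)+2\omega n$ edges are left. Thus the total change in $\Sigma$ is at least
\begin{equation}\label{eq:profit}
o-(k-t(x))^+-\theta n.
\end{equation}

Suppose $x\in X_1$. No edges were postponed, so we are done if the first stage colours all remaining edges. Otherwise $o\ge(k-b-2\omega n)^+$, and~\eqref{eq:profit} is at least $-O(\theta)n$.

Suppose $x\notin X_1$, so $b\le1.1\beta n$. By~\eqref{eq:profit}, it suffices to show that $o>k+\beta n$. Suppose not. By K\"onig's theorem, there are $a_1$ edges and $a_2$ colours, with $a_1+a_2=o$, which cover all the edge--colour pairs allowed in the first stage. Let $D$ consist of these $a_2$ colours and the $b$ colours seen by $x$ before that stage. Then $|D|\le k+5\beta n$. Apart from at most $a_1+b+\theta n<0.6n$ exceptions, each outer edge at $x$ has at most $\omega n$ cheap colours outside $D$. In particular $a_2+b\ge k-2\omega n$, so $a_1\le2.2\beta n$. Thus there are at most $5\beta n$ exceptions, and $x$ is normal, a contradiction.

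\step{6}{Remove the remaining irregularities.}
For each $v\in V'$ and each colour $c\in C_v\sm h_{\sqrt\beta}(v)$ still free at $v$, use $c$ on an edge $vw$ of $G[V']$. There are $O(\sqrt\beta)n$ such pairs $(v,c)$ for each $v$, and at most $\eps n$ for each $c$. There are always at least $n/200$ choices for $w$, and we take one which has been chosen least often. No surplus decreases.

Next give each uncoloured atypical edge $uv$ an available colour outside $D_u\cap D_v$. Among the at least $n/3$ choices, take one occupied at the fewest vertices. If $s(u)$ decreases then $s(v)$ increases, so still $\Sigma\ge|C|$.

The uncoloured edges now form a graph $G'$ of typical edges on $V'$. Each vertex of $V'$ sees $O(\kappa)n$ colours, and each colour of $C\cup\bigcup_vD_v$ is occupied at $O(\kappa)n$ vertices. Let $C'_v$ and $S_v$ be the sets of colours free at $v$ in $C_v$ and $D_v$, respectively. All of them are $\sqrt\beta$-heavy at $v$.

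\step{7}{Colour $G'$.}
In Type~1, the sets $C'_v$ make $G'$ an $\alpha$-complete system, and no surplus has decreased since Step~3. So Corollary~\ref{cor:complete} with $C_0=C$ completes the colouring.

Now consider Type~2. Delete each colour which lies in an odd number of the sets $C'_v$ from one of them, so that no set loses more than two colours. Since $\Sigma\ge|C|$, the numbers
\[
q_v:=d_{G'}(v)-|C'_v|-2|S_v|
\]
have sum at most $0$. Also $|q_v|=O(\kappa)n$. By sampling edges with probability $\alpha/10$, choose $R\subseteq G'$ with $\Delta(R)\le\alpha n/5$ and $e_R(S,V'\sm S)\ge\alpha n\min\{|S|,|V'\sm S|\}/50$ for all $S\subseteq V'$.

Let $C_0$ be a set of $2k+\alpha n/10$ new colours, and add it temporarily to $C$, to all sets $C'_v$ and to all lists. Corollary~\ref{cor:complete} applies to $G'-R$, since at each vertex the number of colours exceeds the degree by at least $\alpha n/20$. Keep only the colours from the original set $C$. The uncoloured edges form a graph $G''\supseteq R$ with degrees $d_{G'}(v)-|C'_v|$. For $S\subseteq V'$,
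\[
2e(G''[S])-2\sum_{v\in S}|S_v|\le\sum_{v\in S}q_v-e_R(S,V'\sm S)\le0.
\]
By Hall's theorem, $G''$ has an orientation in which the out-neighbourhood $N_u$ of each vertex $u$ has size at most $|S_u|$.

Let $\Gamma_u$ join $v\in N_u$ to each colour in $S_u\sm D_v$ which is available for $uv$. Every vertex of $\Gamma_u$ has $O(\kappa)n$ non-neighbours on the other side, and $|S_u|\ge\nu n/2$. So Proposition~\ref{prop:hall} gives the matching hypothesis of Lemma~\ref{lem:star} with $a=\alpha n$. By (N1), the sums in that lemma are at most $3\eps n^2$. The resulting matchings colour all of $G''$. This is proper, since the arcs leaving $v$ have distinct colours in $D_v$, and the arcs entering $v$ have distinct colours outside $D_v$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:ext}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A singleton edge meets at most $n-1$ other edges and can be coloured last. So we may assume that there are none. Choose $1/n\ll\gamma\ll\eps_2\ll\eps_1\ll\nu\ll1$, and let $L$ give each edge $n$ colours. By Lemma~\ref{lem:structure} and Corollary~\ref{cor:loose}, we may assume that $L$ is $\eps_2$-tight.

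If $k\ge\eps_1n$, apply Lemma~\ref{lem:tight} with $\eps_2$ and $\eps_1$ in place of $\eps_0$ and $\nu$. Otherwise, replacing every $D_v$ by the empty set shows that $L$ is $\eps_1$-tight of Type~1, and we apply Lemma~\ref{lem:tight} with $\eps_0=\eps_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
In (a), there are $n$ pairwise intersecting edges. In (b), each matching contributes at most $(n-1)/2$ to the sum. In (c), the vertices outside $e$ have degree $n-1$. So with only $n-1$ colours, the colour of $e$ would give a perfect matching of the odd set $V\sm e$. By Theorem~\ref{thm:main}, we have $\chi'(\cH)=n$ in all three cases.

Suppose now that none of (a)--(c) holds. Let $1/n\ll\gamma\ll1$ and $W:=\{v:t(v)\ge2\gamma n\}$.

\case{1}{$|W|\ge\gamma n$.}
The lists $L(e)=[n]$ are $\gamma$-loose by~\eqref{eq:load}. Define $r$ and $U$ as in Section~\ref{sec:loose}, so $h(u)=[n]$ for $u\in U$. We run the proof of Lemma~\ref{lem:large} with all lists equal to $[n-1]$, and with $\cS$ consisting of the sets $W\times\{c\}$. Only the colouring of $\cF$ in Case~2 of that proof needs to be changed, as described below. Let $B'$ be the set of colours which end up free at fewer than $\mu|W|/3$ vertices of $W$. We will apply Lemma~\ref{lem:loose} with $B:=B'\cup\{n\}$. By~\eqref{eq:surplus}, its condition (iv) becomes $t(u)+g_u\ge|B'|$.

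In Case~1 of the proof of Lemma~\ref{lem:large}, a colour of $B'$ is used only on a single huge edge $e$, and $|e\cap W|>0.6|W|$ by~\eqref{eq:free}. So $|B'|\le1$. Suppose $B'=\{c\}$. The vertices of slack $0$ lie outside $e$ and are joined in $G$ to all other vertices. Since (c) fails, there is a matching $F$ in $G$ which covers them and avoids $e$. Give $F$ the colour $c$. Then $t(u)+g_u\ge1$ for all $u\in U$.

In Case~2 of that proof, volume bounds give $|W|\ge0.9n$ and $|e|\le n/10$ for all edges $e$. We partition $\cF$ into at most $n-1$ matchings and give them distinct colours. A colour can then lie in $B'$ only if its matching covers at least $|W|/2$ vertices. If some vertex lies in no edge of $\cF$, apply Lemma~\ref{lem:fpp} on the other $n-1$ vertices, which gives $B'=\varnothing$. Otherwise all slacks are at least $\sqrt n/2$. Apply Theorem~\ref{thm:stab}(ii) to $\cF$, and split matchings while there are fewer than $n-1$. At most $7\delta n$ edges lie in matchings with more than one edge. By the Cauchy--Schwarz inequality, their sizes sum to $O(\sqrt\delta)n^{3/2}$. Hence $|B'|\le\sqrt n/2$.

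In each case, Lemma~\ref{lem:loose} gives a colouring of $\cH$ which does not use the colour $n$.

\case{2}{$|W|<\gamma n$.}
Now all edges have size $O(\gamma)n$, and the hyperedges have volume $O(\gamma)$. Fix a large absolute constant $r$. Let $\cK$ consist of the hyperedges, the graph edges meeting $W$, and $t(v)$ copies of the singleton $\{v\}$ for each $v\in V$. Vertices of $W$ have degree $n-1$ in $\cK$, and each other vertex $v$ has degree $n-1-d_{G-W}(v)=O(\gamma)n$. It suffices to colour $\cK$ properly with $n-1$ colours so that the number of vertices covered by each colour is $O(\gamma)n$ and has the parity of $n$. Lemma~\ref{lem:complete} then colours $G-W$.

\step{1}{Pair the members of $\cK$ of odd size.}
List the hyperedges of odd size cyclically as $e_1,\dots,e_m$. Let those with at least two vertices in $W$ be consecutive, and for each $x\in W$, let those meeting $W$ exactly in $x$ be consecutive. If $m\ge2$, choose $w_i\in e_i\sm e_{i-1}$, with $w_i\notin W$ whenever $|e_i\cap W|\le1$. If $m=1$, choose $w_1\in e_1$.

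Pair $e_{i-1}$ with a copy of $\{w_i\}$. By~\eqref{eq:slack}, the other singletons can be paired along the edges of the following simple graph. It contains all pairs lying in no edge of $\cH$. Inside each hyperedge of even size, it is complete apart from a perfect matching. Inside $e_i$, it is complete apart from a path of length two centred at $w_i$ and a perfect matching of the other vertices. At least half of all our pairs consist of two singletons.

The members of each pair are disjoint, except for $e_1$ and $\{w_1\}$ when $m=1$. If $m=1$ and $n$ is even, then as (c) fails, $\cK$ contains a singleton $\{a\}$ with $a\notin e_1$. It is paired with some $\{b\}$, and we may choose $w_1\ne b$. In this case, pair $e_1$ with $\{a\}$ and $\{w_1\}$ with $\{b\}$ instead.

\step{2}{If $n$ is odd, put one odd member into each colour class.}
Since $2\sum_e\lfloor|e|/2\rfloor=n(n-1)-\sum_vt(v)-m$ and (b) fails, there are at least $(n-1)/2$ pairs. Mark exactly $(n-1)/2$ pairs, including at least $n/5$ pairs of singletons, and including the pair containing $e_1$ if $m=1$.

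Any two sets which are hyperedges of even size or unions of pairs share at most three vertices. So at most one such set $e^*$ contains more than $60\%$ of the marked pairs of singletons. If $e^*$ is the union of a pair, we ensure that this pair is marked. If $e^*$ is a hyperedge of even size, then as (c) fails, $\cK$ contains a singleton outside $e^*$, and we ensure that its pair is marked. In both cases we unmark one pair of singletons if necessary.

Give the $n-1$ members of marked pairs distinct colours. If $e^*$ is a hyperedge of even size, give it the colour of the chosen singleton outside it.

\step{3}{Colour the rest of $\cK$.}
Replace each unmarked pair by its union. (If $n$ is even, no pair is marked.) All uncoloured members now have even size, so any proper extension has the required parities. Each of them has at least $n/20$ available colours. Split the colours randomly into two classes, so that each has at least $n/50$ available colours in both classes.

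First consider the uncoloured members of size greater than $r+1$. Each is a hyperedge of size greater than $r$, possibly with one added vertex. By Lemma~\ref{lem:reorder}, these hyperedges are $n/1000$-degenerate. Each vertex is added to $O(\gamma)n$ hyperedges, so it lies in at most $n/r+O(\gamma)n$ of the members considered. Hence any $N$ of these members contain at most $Nn/400$ intersecting pairs, and so they are $n/200$-degenerate. Colour them greedily from the first class.

Next consider the remaining members which do not meet $W$ in exactly one vertex. By the choice of the cyclic order, each vertex lies in $O(\gamma)n$ of them. Colour them greedily from the second class. In both stages there are always at least $n/100$ choices, and we take a colour covering the fewest vertices. So every colour covers $O(\gamma)n$ vertices.

Finally consider each $x\in W$ in turn. At least $n/3$ members at $x$ are uncoloured, and their number equals the number of colours free at $x$. Each has at most $r$ other vertices, all outside $W$, so all but $O(\gamma)n$ of these colours are available for it. By the choice of the cyclic order, each vertex other than $x$ lies in $O(1)$ of these members. So each colour free at $x$ is available for all but $O(\gamma)n$ of them. Proposition~\ref{prop:hall} therefore colours all members at $x$. This last stage adds at most $(r+1)|W|=O(\gamma)n$ vertices to each colour class, which completes the proof.
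\end{proof}

\end{document}
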